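# Primitive points on elliptic curves with complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the qualitative form of the Lang–Trotter conjecture on primitive points for every elliptic curve over $\mathbf Q$ with complex multiplication. A rational point of infinite order generates the reduction at infinitely many primes if and only if its conjectural density is positive, and these primes then have positive lower density. The proof uses the recently established extended Riemann hypothesis. That hypothesis alone did not settle the case of supersingular primes, which for many curves are the only candidates. We reach them by combining an analysis of entanglement with a bilinear estimate for the numbers $p+1$.

## 1. Introduction

In 1977, Lang and Trotter [5] carried Artin's primitive root conjecture over to elliptic curves. Let $E/\mathbf Q$ be an elliptic curve and $P\in E(\mathbf Q)$ a point of infinite order. We call $P$ *primitive* at a prime $p$ of good reduction if it generates $E(\mathbf F_p)$.

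As in Artin's problem, this amounts to one Frobenius condition for each prime $\ell$. Put $G=\mathrm{Gal}(\overline{\mathbf Q}/\mathbf Q)$, choose $Q_\ell$ with $\ell Q_\ell=P$, and define
$$S_\ell=\{\sigma\in G:\ \sigma Q_\ell-Q_\ell\text{ generates }E[\ell]/(\sigma-1)E[\ell]\}.\tag{1.1}$$
For $p\ne\ell$, the index of $\langle P\rangle$ in $E(\mathbf F_p)$ is prime to $\ell$ exactly when the Frobenius at $p$ lies in $S_\ell$. The conjecture is that the primes at which $P$ is primitive have density $\delta=\nu(S)$, where $S=\bigcap_\ell S_\ell$ and $\nu$ is the normalized Haar measure. By Chebotarev's theorem, their upper density is at most $\delta$.

There is an algebraic difficulty, since the conditions $S_\ell$ may be entangled. For the multiplicative group, Moree and Stevenhagen [7] describe this entanglement, and the vanishing it can cause, in arbitrary rank.

There is also an analytic difficulty, since infinitely many conditions are imposed at once. For the multiplicative group, Hooley [3] overcame it with the extended Riemann hypothesis (ERH), which states that every zero of a Dedekind zeta function in the strip $0<\operatorname{Re}s<1$ has real part $1/2$. This was proved in 2026 in work of OpenAI, and we quote it from Liu [6, Theorem 1.1]. These proofs are recent preprints. A reader who prefers not to rely on them may regard our results as conditional on ERH.

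For elliptic curves, Hooley's argument does not suffice. Suppose that $E$ has complex multiplication by an order in the field $K$. Gupta and Murty [1], working with maximal orders, obtained the expected density from ERH for the ordinary primes, which split in $K$. For the inert primes they had results only for subgroups of large rank. These primes are supersingular, and $E(\mathbf F_p)$ has order $p+1$. For $p$ of size $x$, ERH controls the primes $\ell<x^{1/4}$ and a height argument controls $\ell>x^{2/3}$. No method is known in between.

The supersingular primes cannot be ignored. On the twists of $X_0(49)$, for instance, no ordinary reduction at an odd prime is cyclic.

**1.2. Theorem.** *Let $E/\mathbf Q$ have complex multiplication, and let $P\in E(\mathbf Q)$ have infinite order. Then the following are equivalent:*

*(a) $P$ is primitive at infinitely many primes;*

*(b) the set $S$ is non-empty;*

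*(c) the Lang–Trotter density $\delta$ is positive;*

*(d) the primes at which $P$ is primitive have positive lower density.*

We do not prove that the density equals $\delta$. Instead, we show that enough supersingular primes satisfy the conditions at small $\ell$ while $p+1$ has no prime factor in the inaccessible range. This requires information on the factors of $p+1$ well beyond $x^{1/2}$.

For $p-1$, such information was obtained unconditionally by OpenAI [8, 9], following work on divisibility graphs by Helfgott and Radziwiłł [2] and Pilatte [10]. The bilinear estimate stated in [8] has the other shift and different coefficients, so we prove the one we need. The plan of the proof is taken from [8]: marking by small primes, passage to a determinant equation, padding, a Diophantine condition on lattice vectors, and averaging over a base vector. The use of marks of two sizes is from [9].

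We depart from these papers by taking one mark much larger than all the padding, which ERH makes affordable. Their long combinatorial expansion can then be replaced by a bound for random submatrices in the style of Rudelson and Vershynin [12].

Section 2 treats the entanglement. Section 3 proves the bilinear estimate, and Section 4 applies it to $p+1$. In Section 5 we prove Theorem 1.2. The last section gives explicit criteria at supersingular primes.

## 2. Entanglement of the Lang–Trotter conditions

Let $\mathcal O\subset K$ be the endomorphism ring of $E$ over $\overline{\mathbf Q}$. Put $G^+=\mathrm{Gal}(\overline{\mathbf Q}/K)$ and $G^-=G\setminus G^+$. The group $E[n]$ is free of rank one over $\mathcal O/n\mathcal O$. The action of $G^+$ is $\mathcal O$-linear. That of $G^-$ is antilinear, so its elements have trace $0$ on every Tate module.

The group $G$ acts by affine maps on $X_\ell=Q_\ell+E[\ell]$, and this action is unramified outside $\ell$ and the bad primes. Any $\sigma$ without non-zero fixed points on $E[\ell]$ lies in $S_\ell$. We write $S(y)=\bigcap_{\ell\le y}S_\ell$.

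We use the main theorem of complex multiplication [15, §7] in the following form. Let $\ell$ be prime to the conductor of $\mathcal O$, and put $U_\ell=(\mathcal O\otimes\mathbf Z_\ell)^*$. The Artin symbol of $u\in U_\ell$ is represented by a product of inertia elements over $\ell$, and it acts on the torsion of $E$ as
$$\psi(u)u^{-1}.\tag{2.1}$$
Here $u$ acts on the $\ell$-primary part only, and $\psi:U_\ell\to\mathcal O^*$ is a character, trivial if $E$ has good reduction at $\ell$.

**2.2. Lemma.** *If $S\cap G^+$ is non-empty, then $\nu(S(y)\cap G^+)\gg(\log y)^{-2}$.*

**Proof.** Each $S(y)\cap G^+$ is open and non-empty. For large $\ell$, products of inertia elements over $\ell$ act trivially on $X_{\ell'}$ for $\ell'\neq\ell$, and by 2.1 they induce all of $(\mathcal O/\ell\mathcal O)^*$ on $E[\ell]$. At most a fraction $2/(\ell-1)$ of this group has a non-zero fixed point. Imposing $S_\ell$ therefore multiplies the measure by at least $1-2/(\ell-1)$. ∎

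On $G^-$, our analytic information will be restricted to arithmetic progressions, so we need to know how far $S$ is from being defined by congruences. Let $G'$ be the closed commutator subgroup, so that $G/G'=\widehat{\mathbf Z}^*$. A *congruence set* is the inverse image in $G$ of a subset of some $(\mathbf Z/q\mathbf Z)^*$.

Let $T_\ell\subset E[\ell]$ be the group of translations of $X_\ell$ induced by $G'$. It is stable under $G$. Suppose that every $\sigma$ in a congruence set $\Omega$ is such that $(\sigma-1)E[\ell]$ is a line not containing $T_\ell$. Averaging over $T_\ell$ then gives
$$\nu(\Omega\cap S_\ell)=(1-1/\ell)\,\nu(\Omega).\tag{2.3}$$

**2.4. Theorem.** *Suppose that $S_2\cap S_3\cap G^-$ is non-empty. Then one of the following holds.*

*(i) For every $y\ge5$ there is a congruence set $\Omega\subset G^-$ with*
$$\nu(\Omega)\gg 1/\log y,\qquad \nu(\Omega\cap S(y))\ge\tfrac12\nu(\Omega).$$

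*(ii) We have $K=\mathbf Q(\sqrt{-3})$ and $E(\mathbf Q)[2]=0$, and $S\cap G^+$ is non-empty.*

**Proof.** Call a non-empty congruence set *simple* if it is defined by prescribing the values of some quadratic characters, and possibly requiring one cubic character to be non-trivial. For (i), it suffices to find a simple $\Omega_0\subset G^-$ such that $S_2\cap S_3$ fills at least half of every congruence subset of $\Omega_0$.

Indeed, an element of $G^-$ lies in $S_\ell$ unless its image in $\widehat{\mathbf Z}^*$ is $-1\bmod\ell$. Multiplying by a square, we find an element of $\Omega_0$ on which the cubic character modulo $7$ is non-trivial. For $\ell=5$ and $\ell\ge11$, the sixth powers modulo $\ell$ form a non-trivial group, and multiplying the $\ell$-component by a sixth power preserves $\Omega_0$. So we can avoid $-1\bmod\ell$ at all $\ell\ge5$ dividing the modulus of $\Omega_0$. Doing so at the other primes $5\le\ell\le y$ retains a fraction $\gg1/\log y$.

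Fix $\sigma_0\in S_2\cap S_3\cap G^-$.

*Case 1: $E(\mathbf Q)$ has a subgroup $C$ of order $2$.* An element lies in $S_2$ if and only if it acts non-trivially on $E[2]$ and $\sigma Q_2-Q_2\notin C$. These are conditions on two quadratic characters. It remains to find a simple set containing $\sigma_0$ such that $S_3$ fills at least $2/3$ of each of its congruence subsets.

If $\sigma_0\equiv1\bmod 3$, this congruence defines such a set in $G^-$. Otherwise, let $I$ be the set of $\sigma\in G^-$ that are $-1\bmod3$. Each $\sigma\in I$ has eigenvalues $\pm1$ on $E[3]$, and lies in $S_3$ if and only if $\sigma^2$ is a non-trivial translation of $X_3$. There are three possibilities.

- If $T_3=E[3]$, we apply 2.3 on $I$.
- If $T_3$ is the line fixed by $\sigma_0$, we apply 2.3 on the elements of $I$ acting trivially on $T_3$.
- Otherwise $T_3$ lies in the $(-1)$-eigenline of $\sigma_0$, so the translation $\sigma_0^2$ is not in $T_3$. The affine group of $X_3$ has no element of order $9$, so the image of $G$ in it has a cubic character $c$ with $c(\sigma_0)\ne1$. Every $\sigma\in I$ with $c(\sigma)\ne1$ lies in $S_3$.

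*Case 2: $E(\mathbf Q)[2]=0$.* Some element of $G^+$ has order $3$ on $E[2]$. Elements of $G^-$ have trace $0$, so they must all act on $E[2]$ with order $2$. As $\sigma_0^2$ is a non-trivial translation of $X_2$, taking commutators gives $T_2=E[2]$. By 2.3, the set $S_2$ fills half of every congruence subset of $G^-$. So (i) holds if $S_3\cap G^-$ contains a simple set. For $K\ne\mathbf Q(\sqrt{-3})$, the congruence $\sigma\equiv1\bmod3$ provides one.

Let $K=\mathbf Q(\sqrt{-3})$. The conductor of $\mathcal O$ is $1$ or $3$, as conductor $2$ would give a rational point of order $2$. The group $G^+$ acts on $E[2]\cong\mathbf F_4$ by a non-trivial cubic character $c_1$. We have $\mathcal O/3\mathcal O=\mathbf F_3[\epsilon]$ with $\epsilon^2=0$, and the line $C=\epsilon E[3]$ is stable under $G$.

Suppose first that $G^+$ acts non-trivially on $C$. Then some $\sigma\in G^+$ has no non-zero fixed point on $E[6]$. For $\ell\geq5$, let $H_\ell\subset(\mathcal O/\ell\mathcal O)^*$ be the group induced by the elements of $G^+$ that fix the torsion prime to $\ell$. It is stable under conjugation, and has index at most $6$ by 2.1. For inert $\ell$ it has order at least $4$. For split $\ell$ its two projections to $\mathbf F_\ell^*$ have equal order, which is at least $3$. In both cases, every coset of $H_\ell$ contains an element without non-zero fixed points. Adjusting $\sigma$ at each $\ell\geq5$ gives (ii), by compactness.

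Suppose now that $G^+$ acts trivially on $C$. It acts on $E[3]$ as $1+c_2(\sigma)\epsilon$, and $c_3(\sigma)=\sigma Q_3-Q_3\bmod C$ is a homomorphism on $G^+$.

If $c_2$ and $c_3$ are both non-trivial, some $\sigma\in G^+$ lies outside the three kernels of $c_1,c_2,c_3$, as in [7, Theorem 6.2]. It belongs to $S_2\cap S_3$. For $\ell\geq5$ the values of $\psi$ act trivially on $C$, so $\psi^3=1$. The Artin symbols of cubes in $U_\ell$ therefore affect neither the $c_i$ nor the torsion prime to $\ell$. The cubes in each residue field over $\ell$ form a non-trivial group, so we can again remove all fixed points and obtain (ii).

If $E[3]$ has a quotient of order $3$ with trivial $G$-action, then $\sigma Q_3-Q_3$ defines a homomorphism from $G$ to this quotient. Its non-vanishing defines $S_3\cap G^-$, which is therefore simple. This covers the case of trivial $c_2$, and the case in which $G$ acts non-trivially on $C$.

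In the remaining case, $c_3$ is trivial and $G$ fixes $C$. Since $[G:G^+]$ is prime to $3$, we can choose $Q_3$ so that $\sigma Q_3-Q_3\in C$ for all $\sigma\in G$. This is again a homomorphism whose non-vanishing defines $S_3\cap G^-$. ∎

## 3. A bilinear estimate

From now on $x$ is large, $L=\log x$ and $W=\exp\sqrt L$. An integer is *rough* if it has no prime factor up to $W$. We write $e(t)=\exp(2\pi it)$ and denote the divisor function by $\tau$. For the standard tools of analytic number theory we refer to [4].

Fix $r=1000$. Let $\mathcal P_0,\dots,\mathcal P_r$ be the sets of primes in disjoint intervals $(Y,2Y]$, $(z_1,2z_1],\dots,(z_r,2z_r]$, where
$$2^{L^{0.3}}\le Y\le2^{L^{0.4}},\qquad 2^{L^{0.01}}\le z_i\le2^{L^{0.02}}.$$
Put $Z=z_1\cdots z_r$. A *mark* is a product $a=a_0a_1\cdots a_r$ with $a_i\in\mathcal P_i$, and we write $a_*=a/a_0$.

**3.1. Theorem.** *Let $M,N\ge x^{1/50}$ with $MN\asymp x$. Let $\alpha$ and $\beta$ be bounded by $1$ and supported on the rough integers in $(M,2M]$ and $(N,2N]$. Suppose that their Dirichlet convolution $A$ satisfies*
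$$\Big|\sum_kA(k)\chi(k)k^{it}\Big|\le xY^{-3}\tag{3.2}$$
*for $|t|\le Y$ and all Dirichlet characters of modulus at most $Y$. Then, with $a$ ranging over the marks,*
$$\sum_h\Big|\sum_aA(ah-1)\Big|^2\ll xYZL^{-98}.$$

The proof occupies the rest of this section. We may assume $M\ge N$.

Expand the square as a sum over pairs of marks $a,b$. By Shiu's bound [16] for $\tau^2$ in progressions, each pair contributes $O(xL^3/YZ)$. There are $O(Y^2Z^2L^{-200})$ pairs with a common factor, and we discard them. For a function $\phi$ on $\mathbf Z$, put
$$\Sigma(\phi)=\sum_{(a,b)=1}\ \sum_{k,k'}A(k)\overline{A(k')}\,\phi(bk-ak'+b-a).$$
The coprime pairs contribute $\Sigma(\mathbf 1_0)$, where $\mathbf 1_0$ is the indicator function of $0$.

Fix a smooth even real function $\xi$ supported in $[-1,1]$, with integral $1$. Let $\mathcal F\subset\mathbf R/\mathbf Z$ be the set of fractions with denominator at most $Y^{0.01}$, and define
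$$H(t)=Y^{-0.9}\xi(tY^{-0.9})\sum_{\omega_0\in\mathcal F}e(\omega_0t),\qquad\phi=\mathbf 1_0-H.$$
We have $H\ll Y^{-0.88}$. By Poisson summation, $\widehat H(\omega)=\sum_tH(t)e(-\omega t)$ is bounded. If $\omega$ has distance $\eta$ from $\mathcal F$, then
$$\widehat\phi(\omega)\ll Y^{0.9}\eta+Y^{-1},\qquad\text{and}\qquad \widehat H(\omega)\ll Y^{-10}\ \text{ for }\eta>Y^{-0.89}.\tag{3.3}$$

**3.4. Lemma.** *We have $\Sigma(H)\ll xY^{1/2}$.*

**Proof.** We fix $a_*$ and $b_*$, at a cost $Y^{o(1)}$. A non-zero term with $a_0=b_0$ must have $b_*(k+1)=a_*(k'+1)$. Such terms total $O(xY^{0.13})$, so we may include them. By 3.3 and Cauchy's inequality, it then suffices to bound
$$\sum_{\omega_0\in\mathcal F}\int_{|\eta|\le Y^{-0.89}}\Big|\sum_{b_0,k}A(k)\,e\big((\omega_0+\eta)b(k+1)\big)\Big|^2d\eta.$$

We remove $e(\eta b)$ by partial summation in $b_0$, and expand $e(\omega_0b(k+1))$ in Dirichlet characters of $b_0$ and $k$. Including the sum over $\mathcal F$, this costs $Y^{0.26+o(1)}$. We are left with $\int|\sum c_ne(n\eta)|^2d\eta$, where $n\asymp X=xYZ$ and
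$$\sum_nc_nn^{it}=b_*^{it}\sum_{b_0\in I}\chi_1(b_0)b_0^{it}\sum_kA(k)\chi_2(k)k^{it}$$
for some interval $I$.

With $U=XY^{-0.89}$, we have
$$\int_{|\eta|\le U/X}\Big|\sum c_ne(n\eta)\Big|^2d\eta\ll\frac1X\int_{\mathbf R}\Big|\sum c_nn^{it}\Big|^2\frac{dt}{(1+|t|/U)^2}.$$
To see this, take a test function of $L^2$-norm $1$ on $|\eta|\le U/X$, and let $F(y)$ be its Fourier transform, smoothly cut off to $y\asymp X$. Then $\int(|F|^2+U^{-2}|yF'|^2)\,dy/y\ll1/X$. The inequality follows by applying Mellin inversion and Cauchy's inequality to $\sum c_nF(n)$.

The range $|t|\le Y$ is negligible by 3.2. For $|t|>Y$, ERH bounds the sum over the primes $b_0$ by $O(Y^{1/2}\log^2(x|t|))$. The mean value theorem for Dirichlet polynomials now bounds the right side by
$$X^{-1}\cdot Y\cdot Ux\,L^{O(1)}=xY^{0.11+o(1)}.$$
The total is $xY^{0.37+o(1)}$. ∎

We next write $\Sigma(\phi)$ as a bilinear form on lattice vectors. Put $J=\lfloor L^{1/5}\rfloor$. Let $\mathcal G$ be the set of products of $J$ distinct primes from each of $\mathcal P_1,\dots,\mathcal P_r$. All its elements are $Y^{o(1)}$.

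Call $g,g'\in\mathcal G$ *adjacent* if they differ in exactly one prime from each $\mathcal P_i$. Then $g=db_*$ and $g'=da_*$ with $d=(g,g')$. Every coprime pair $(a_*,b_*)$ arises from the same number $\mathcal N$ of adjacent pairs. With $n_i=\#\mathcal P_i$, we have
$$\frac{\#\mathcal G}{\mathcal N}=\prod_{i=1}^r\binom{n_i}{J}\Big/\binom{n_i-2}{J-1}\ll ZJ^{-r}.\tag{3.5}$$

Let $\mathcal V$ be the set of primitive $v=(v_1,v_2)\in\mathbf Z^2$ with $N<v_2\le2N$. For $v\in\mathcal V$, define $v^*$ by $\det(v,v^*)=1$ and $0\le v_2^*<v_2$, and put $\theta_v=v_2^*/v_2$. Every $w\in\mathbf Z^2$ can be written as
$$w=\lambda v+\gamma v^*,\qquad\gamma=\det(v,w),\qquad w_2/v_2=\lambda+\gamma\theta_v.$$
In particular, $w\in\mathcal V$ is determined by $v$ and $\gamma$.

Call $v$ *regular* if $\gamma\theta_v$ has distance more than $Y^{-3/4}$ from $\mathbf Z$ for all $1\le\gamma\le Y^{1/4}$. For regular $v$, no non-zero $w\in\mathbf Z^2$ satisfies
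$$|\det(v,w)|\le Y^{1/4}\quad\text{and}\quad|w_2|\le NY^{-3/4}.\tag{3.6}$$

Since $a_0\ne b_0$, the sum $\Sigma(\phi)$ is four times the average, over all subsets $\mathcal B\subset\mathcal P_0$, of its part with $b_0\in\mathcal B$ and $a_0\notin\mathcal B$. Fix $\mathcal B$.

A *row* is a triple $(v,g,b_0)$ with $v$ regular, $g\in\mathcal G$ and $b_0\in\mathcal B$. A *column* is a similar triple $(w,g',a_0)$ with $a_0\in\mathcal P_0\setminus\mathcal B$. Their *entry* is
$$\phi\big(\det(v,w)/d+b_*b_0-a_*a_0\big)\tag{3.7}$$
if $g,g'$ are adjacent and $d\mid\det(v,w)$, and zero otherwise.

For $j\in\mathbf Z$, call a triple $(v,g,c)$ *$j$-active* if $gc\mid v_1+jv_2$. Let $\mathbf A_j$ be the matrix formed by the $j$-active rows and columns.

In $\Sigma(\phi)$ we write $k=mn$ and $k'=m'n'$, and take
$$v=(gb_0m,\,n'),\qquad w=(g'a_0m',\,n),$$
so that $\det(v,w)=d(bk-ak')$. These vectors are primitive in every non-zero term. Indeed, a common prime factor of the coordinates would exceed $W$ and divide $bk-ak'$. This number is smaller than $W$ in absolute value, and it is non-zero because $k,k'$ are rough and $a\neq b$.

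Define $f(v,g,b_0)=\alpha_m\overline{\beta_{n'}}$ and $f'(w,g',a_0)=\overline{\alpha_{m'}}\beta_n$. Apart from the terms with an irregular vector, our sum is
$$\mathcal N^{-1}f^{\mathsf T}\mathbf A_0f',\qquad\text{with }\ \|f\|^2,\|f'\|^2\ll xY\,\#\mathcal G.\tag{3.8}$$
All vectors that occur have first coordinate in $(0,B]$, where $B=4MY\max\mathcal G$. Note that $B\ge N$ and $BN=xY^{1+o(1)}$.

The next lemma allows us to replace $j=0$ by a random $j$. Put $R=\lceil L^{0.4}\rceil$. A *pattern* is a list of at most $2R$ triples $((\lambda_i,\gamma_i),g_i,c_i)$. Here $(\lambda_i,\gamma_i)$ is a primitive vector in $[-Y^2,Y^2]^2$, $g_i\in\mathcal G$ and $c_i\in\mathcal P_0$. Each triple may carry the label "regular" or "irregular".

Let $n(j)$ count the $v\in\mathcal V$ with $0<v_1\le B$ for which every $v^{(i)}=\lambda_iv+\gamma_iv^*$ lies in $\mathcal V$, agrees with its label, and makes $(v^{(i)},g_i,c_i)$ $j$-active.

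**3.9. Lemma.** *Uniformly in $j$ and the pattern, $n(j)=n(0)+O(BN^{0.95})$.*

**Proof.** Fix $s=v_2$ and write $s^*=v_2^*$. We count pairs $(v_1,s^*)$ with $v_1s^*\equiv1\pmod s$.

The second coordinate of $v^{(i)}$ is linear in $s^*$. Modulo $1$, the number $\theta_{v^{(i)}}$ is a fractional linear function of $s^*/s$ with coefficients $O(Y^2)$. Membership of $\mathcal V$ and the labels therefore restrict $s^*$ to a union of $x^{o(1)}$ intervals.

Let $q$ be the least common multiple of the $g_ic_i$, so that $q\le Y^{4R}=x^{o(1)}$. Write $s=s_1s_2$, where $s_2$ is the largest divisor of $s$ prime to $q$. As $v_1^*=(v_1s^*-1)/s$, the remaining conditions for $j=0$ consist of a condition on $(v_1,s^*)$ modulo $s_1q$, together with $v_1s^*\equiv1\pmod{s_2}$. The conditions for general $j$ are the same ones, applied to $(v_1+js,s^*)$. Thus $j$ merely translates the interval in which $v_1$ lies.

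Fix a pair of classes modulo $s_1q$ and an interval for $s^*$. By completion and Weil's bound for Kloosterman sums, the count is a main term depending only on the lengths of the intervals, plus $O(BN^{-1/2}x^{o(1)})$. The values of $s$ with $s_1\le N^{1/8}$ thus give a total error $BN^{3/4}x^{o(1)}$.

The number of other $s$ is at most
$$2N^{15/16}\prod_{p\mid q}(1-p^{-1/2})^{-1}\le N^{15/16}x^{o(1)},$$
and each contributes at most $B$. ∎

From now on, $j$ is uniformly distributed modulo the product of all primes in the $\mathcal P_i$.

We can now dispose of the irregular vectors. There are $O(BNY^{-1/2})$ irregular $v$ with $0<v_1\le B$. For each of them, the absolute values of 3.7 have sum $Y^{2.02+o(1)}$ at most, taken over all $g,g',a_0,b_0,w$. Two given triples are both $j$-active with probability at most $Y^{-2}$. By Lemma 3.9 for patterns of length two, the terms omitted in 3.8 total $O(xY^{0.53})$.

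**3.10. Lemma.** *Fix $v^0\in\mathcal V$, and keep only the rows and columns whose vector $v$ satisfies $|\det(v^0,v)|\le Y^2$. Outside a set of $j$ of probability at most $e^{-L}$, the resulting submatrix of $\mathbf A_j$ has operator norm $O(L^2J^{r/2})$.*

**Proof.** At most $Y^4$ rows and columns are kept. We condition on $j$ modulo the primes in $\mathcal P_1,\dots,\mathcal P_r$. Let $\mathbf K$ be the matrix on the triples $(v,g,c)$ with $g\mid v_1+jv_2$ and $c\nmid v_2$.

For each $c\in\mathcal P_0$, the triples with last entry $c$ fall into $c$ *blocks*, according to the value of $-v_1/v_2\bmod c$. We obtain our submatrix by choosing one block for each $c$, uniformly and independently.

The matrix Chernoff inequality [17, Theorem 1.1] implies the following. If $\mathbf X_c$ are independent positive semidefinite matrices of size $D$ and norm at most $\rho$, then
$$\Pr\Big(\Big\|\sum\mathbf X_c\Big\|\ge t\Big)\le De^{-t/\rho}\qquad\text{for }t\ge e^2\Big\|\sum\mathbb E\,\mathbf X_c\Big\|.$$
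Let $\mathbf M'$ arise from a matrix $\mathbf M$ by our random choice of row blocks. Then $\mathbf M'^*\mathbf M'$ is such a sum, with expectation at most $\mathbf M^*\mathbf M/Y$. Except with probability $Y^4e^{-L^2}$, we therefore have
$$\|\mathbf M'\|^2\le e^2\|\mathbf M\|^2/Y+L^2\max\|\text{row block of }\mathbf M\|^2.$$
The same holds for columns.

We first choose the columns, applying this to $\mathbf K$ and to each of its $O(Y^2)$ row blocks, and then choose the rows. It suffices to prove:

(a) $\|\mathbf K\|\ll Y$;

(b) each row block and each column block has squared norm $O(J^rY)$;

(c) the intersection of a row block with a column block has norm $O(1)$.

For (b) and (c) we treat the two parts of $\phi=\mathbf 1_0-H$ separately. The squared norm of a matrix is at most its largest absolute row sum times its largest absolute column sum. By symmetry, we need only consider the sums along a fixed row $(v,g,b_0)$.

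*The part $\mathbf 1_0$.* A non-zero entry has $w=\lambda v+(g'a_0-gb_0)v^*$. Let $c$ be either $a_0$ or $a_*$. Then $c$ divides $g'a_0$ and is prime to $gb_0$. The congruence $c\mid w_1+jw_2$ reads
$$\lambda(v_1+jv_2)\equiv gb_0(v_1^*+jv_2^*)\pmod c.$$
The two expressions in parentheses are coprime, so this leaves at most one class for $\lambda$ modulo $c$. Since $N<w_2\le2N$, it follows that
$$(g'a_0/c)\,\theta_v\bmod1\ \text{ lies in an interval of length }1/c,\tag{3.11}$$
and this interval depends only on the row, on $c$, and on $j\bmod c$.

Within one column block we take $c=a_0$. By regularity, at most one $g'$ satisfies 3.11. So the row sum over a block is at most $1$.

For the full row sum, fix one of the at most $J^rZ$ elements $g'$ adjacent to $g$, and take $c=a_*$. By Dirichlet's theorem, there is a reduced fraction $u/q$ with $q\le Y^{3/4}$ and $|qd\theta_v-u|\le Y^{-3/4}$. Regularity gives $q>Y^{1/4}/d>Z$. Among any $q$ consecutive integers $a_0$, only $O(q/Z)$ can then satisfy 3.11. The full row sum is therefore $O(J^rY)$.

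*The part $H$.* The full row sum is at most $Y^{1.02+o(1)}$. Within one column block, and for fixed $g'$, the vectors $w$ lie in a lattice of index $a_0>Y$. They also lie in a parallelogram of area at most $2dY^{0.9}<Y$, so they are collinear. If there were more than $Y^{3/4}+1$ of them, the difference of two would satisfy 3.6. The row sum over a block is therefore at most $Y^{-0.13+o(1)}$. This proves (b) and (c).

*Proof of (a).* Fix $g$ and $g'$, at a cost $Y^{o(1)}$. Non-zero entries have $|\det(v,w)|\le Y_1$ for some $Y_1=Y^{1+o(1)}$. If we group the vectors by their slope $v_1/v_2$ into intervals of length $Y_1/N^2$, only equal or neighbouring groups interact. So we may assume that all vectors lie in the convex body
$$|w_2|\le2N,\qquad|\det(v,w)|\le8Y_1,$$
for a single regular $v$. Fourier inversion for $\phi$, with Parseval's identity in $a_0$ and $b_0$, bounds the norm by
$$\sup_\omega\ |\widehat\phi(\omega)|\cdot\big\|\big(e(\omega\det(v',w)/d)\big)_{v',w}\big\|.\tag{3.12}$$

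The body has area $\asymp Y_1$, and its first minimum is at least $Y^{-3/4-o(1)}$ by 3.6. In a reduced basis, its lattice points have coordinates bounded by $X_1$ and $X_2$, with $X_1X_2\ll Y_1$ and $1\le X_2\le X_1\le Y^{3/4+o(1)}$. The matrix in 3.12 is then a submatrix of a tensor product of two matrices $(e(\pm\omega yy'/d))$, with $|y|\le X_1$ and $|y'|\le X_2$.

Choose a reduced fraction $u/q$ with $q\le Y^{0.95}$ and $|\omega/d-u/q|\le q^{-1}Y^{-0.95}$. Vinogradov's bilinear inequality bounds the norm of the tensor product by
$$Y^{o(1)}(Y/q+Y^{3/4}+q).$$
For $q>Y^{0.01}$ this is at most $Y^{0.99+o(1)}$. For $q\le Y^{0.01}$, the number $\omega$ is within $dY^{-0.95}$ of $\mathcal F$, and 3.3 gives $\widehat\phi(\omega)\ll Y^{-0.05+o(1)}$. In both cases 3.12 is at most $Y^{0.99+o(1)}$. ∎

**Proof of Theorem 3.1.** Let $\mathbf S_j$ be the real symmetric matrix with off-diagonal parts $\mathbf A_j$ and $\mathbf A_j^{\mathsf T}$. A step along a non-zero entry changes the slope by at most $Y_1/N^2$. So a walk of length $2R$ starting at $v^0$ stays among the triples kept in Lemma 3.10. As $|f|\le1$, Cauchy's inequality gives
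$$\|\mathbf S_0^Rf\|^2\le Y^4\sum_\sigma\mathbf S_0^{2R}(\sigma,\sigma),$$
where $\sigma$ ranges over the active rows with $0<v_1\le B$.

Expand the right side into closed walks, and write each walk in the basis $v,v^*$ of its starting vector. There are $Y^{O(R)}=x^{o(1)}$ patterns. The weight of a walk depends only on its pattern, and is at most $2^{2R}$ in absolute value. By Lemma 3.9, the sum over $\sigma$ differs by $O(BN)$ from the expectation of the same sum for $\mathbf S_j$.

Let $\Delta\asymp L^2J^{r/2}$ be the bound in Lemma 3.10. For each starting row, the exceptional $j$ contribute at most $e^{-L}(2Y^4)^{2R}<1$ to the expectation. Hence
$$\|\mathbf S_0^Rf\|^2\le xY^7\Delta^{2R}.$$
The spectral theorem and Hölder's inequality give $\|\mathbf S_0f\|^{2R}\le\|f\|^{2R-2}\|\mathbf S_0^Rf\|^2$. Since $Y^{1/R}\ll1$, we obtain $\|\mathbf S_0f\|\ll\Delta(xY\#\mathcal G)^{1/2}$. By 3.5 and 3.8, it follows that
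$$\Sigma(\phi)\ll xYZ\,L^2J^{-r/2}\ll xYZL^{-98}.$$
Together with Lemma 3.4, this proves the theorem. ∎

## 4. Large prime factors of $p+1$

We now let the intervals of Section 3 vary. Let $\mathcal Q_i$ be the set of primes in the intervals $(2^u,2^{u+1}]$, where the integer $u$ satisfies
$$L^{0.3}\le u<L^{0.4}\quad(i=0),\qquad L^{(r+i-1)/(100r)}\le u<L^{(r+i)/(100r)}\quad(1\le i\le r).$$
A mark is now a product of one prime from each $\mathcal Q_i$. The marks split into $O(L^{21})$ sets of the kind considered before.

Each sum $\mathcal L_i=\sum_{p\in\mathcal Q_i}1/p$ tends to infinity. By Turán's second moment argument, $p+1$ has $(1+o(1))\mathcal L_i$ prime divisors in $\mathcal Q_i$ for almost all primes $p\in(x,2x]$. It is then divisible by $(1+o(1))\mathcal L$ marks, where $\mathcal L=\prod_i\mathcal L_i$.

Let $\mathbf 1_W$ be the indicator function of the rough integers, and put
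$$V=\prod_{p\le W}(1-1/p),\qquad\Lambda^\flat=\Lambda-V^{-1}\mathbf 1_W.$$

**4.1. Theorem.** *Fix a Dirichlet character $\chi$ modulo $q$ and a smooth function $\Phi$ with compact support in $(0,\infty)$. Let $|c_s|\le1$ be supported on $s\le x^{1/2}$, and put $w(n)=\sum_{asl=n}c_s\Lambda^\flat(l)$, where $a$ ranges over the marks. Then*
$$\sum_n\Lambda(n)\chi(n)\Phi(n/x)\,w(n+1)\ll xL^{-10}.$$

**Proof.** We may restrict to rough $n$. With $U=x^{1/50}$, we multiply Vaughan's identity
$$\Lambda=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*(\Lambda_{>U}*1)\qquad(n>U)$$
by the completely multiplicative function $\chi\mathbf 1_W$.

The first two terms lead to sums over rough $n$ divisible by a rough $d\le U^2$, with coefficients $O(L)$ and smooth weights. Replace $\mathbf 1_W(n)$ by an upper bound sieve $\sum_{k\mid n}\lambda_k$ of level $U$. By the fundamental lemma, the difference has mean value $O(e^{-c\sqrt L})$ for some $c>0$. It is non-negative and $O(\tau(n))$, so its contribution is negligible by Cauchy's inequality.

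Fix $d,k,a,s$ and the class of $l$ modulo $q$. Then $l\asymp y=x/as\ge x^{1/2-o(1)}$ lies in at most one class modulo $d\,[k,q]$, and this class is prime to $d$. If it is not prime to $[k,q]$, it contributes negligibly. Otherwise we evaluate the sum of $\Lambda$ by ERH, and that of $\mathbf 1_W$ by the fundamental lemma. Since $d/\varphi(d)=1+O(L/W)$, the main terms cancel, and the partial sums of $\Lambda^\flat$ are
$$\ll\frac{y}{dk}e^{-c\sqrt L}+y^{1/2}L^2.$$
Summed over $d,k,a,s$, this is acceptable.

In the third term we split both variables into dyadic ranges, and remove $\Phi$ by Mellin inversion. This introduces a twist $n^{it_0}$, and we may assume $|t_0|\le L$. We apply Theorem 3.1 with $\alpha$ coming from $\mu\chi\mathbf 1_W$ and $\beta$ from $(\Lambda_{>U}*1)\chi\mathbf 1_W/L$.

To check 3.2, write $\mu\mathbf 1_W$ as the convolution of $\mu$ with the indicator function of the $W$-smooth integers. Put $\sigma=1-1/\sqrt L$. By ERH, each of the twisted sums of $\alpha$ is
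$$\ll Y\sum_{\substack{k\le2M\\ k\ W\text{-smooth}}}(M/k)^{3/4}\ll YM^\sigma\prod_{p\le W}(1-p^{-\sigma})^{-1}\ll Me^{-\sqrt L/60}.$$
This implies 3.2.

The function $h\mapsto\sum_{sl=h}c_s\Lambda^\flat(l)$ is $O(L\tau(h))$. By Cauchy's inequality and Theorem 3.1, each dyadic piece contributes $O(xL^{-46})$ for each set of marks. Summing over the pieces and the sets of marks, and restoring the factor $L$ in $\beta$, we obtain $O(xL^{-23})$. ∎

The consequence we need involves the constant
$$\kappa=\int_{1/3}^{1/2}\frac{1-\log4u}{1-u}\,du\le6\int_{1/3}^{1/2}(1-\log4u)\,du\cdot\log\frac43<0.143.\tag{4.2}$$
The first inequality holds because $1-\log 4u$ decreases and $1/(1-u)$ increases.

**4.3. Corollary.** *Fix a reduced residue class modulo $q$ and a small $\varepsilon>0$. Consider the primes $p\in(x,2x]$ in this class for which $p+1$ is the product of a prime $\ell\in[x^{1/2+\varepsilon},x^{2/3+\varepsilon}]$ and an $x^{1/4}$-smooth integer. For large $x$, their number is at most*
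$$(\kappa+O(\varepsilon))\frac{x}{\varphi(q)L}.$$

**Proof.** Take $c_s=1/\log(x/s)$ for $x^{1/4}$-smooth $s\in[x^{1/3-2\varepsilon},x^{1/2-\varepsilon}]$, and $c_s=0$ otherwise. Choose $\Phi\ge\mathbf 1_{[1,2]}$ with integral at most $1+\varepsilon$. With $p$ restricted to the given class, consider
$$\sum_p\Phi(p/x)\log p\sum_{asl=p+1}c_s\Lambda(l).\tag{4.4}$$
With $o(x/L)$ exceptions, each prime to be counted contributes at least $(1-o(1))\mathcal LL$.

By Theorem 4.1, we may replace $\Lambda(l)$ by $V^{-1}\mathbf 1_W(l)$ in 4.4. Write $s=s_0s_1$, with $s_0$ $W$-smooth and $s_1$ rough. The terms with $s_0>x^\varepsilon$ are negligible by Rankin's bound. As $as_0$ is the $W$-smooth part of $p+1$, the triple $(p,a,s_1)$ determines $s_0$. Counting the primes $p\equiv-1\bmod as_1$ by ERH, we bound 4.4 by
$$(1+O(\varepsilon))\frac{x\mathcal L}{\varphi(q)}\sum_{s_1}\frac1{Vs_1\log(x/s_1)}.$$
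Here $s_1$ ranges over the rough $x^{1/4}$-smooth integers in $[x^{1/3-3\varepsilon},x^{1/2-\varepsilon}]$.

Give each rough $s_1$ the mass $1/(VLs_1)$ at the point $u=\log s_1/L$. By the fundamental lemma, this measure tends to Lebesgue measure. An integer below $x^{1/2}$ has at most one prime factor above $x^{1/4}$. By Mertens' theorem, those that have one make up the density $\log4u$ at $u\in[1/4,1/2]$. The sum over $s_1$ is therefore $\kappa+O(\varepsilon)$. ∎

## 5. Primitive points

Under ERH, Chebotarev's theorem takes the following form [14, Théorème 4]. Let $F/k$ be a Galois extension of number fields. The number of primes of $k$ of norm at most $x$ with Frobenius in a conjugation-invariant set of proportion $\eta$ is
$$\eta\operatorname{li}(x)+O\big(\eta\,x^{1/2}(\log|\operatorname{disc}F|+[F:\mathbf Q]L)\big).\tag{5.1}$$
The fields below have degree $\ell^{O(1)}$ and are unramified outside $\ell$ and a fixed finite set, so $\log|\operatorname{disc}F|\ll[F:\mathbf Q]\log\ell$.

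By the Kummer theory of Bashmakov and Ribet [11], the Galois group of $K(X_\ell)$ over $K(E[\ell])$ consists of all translations when $\ell$ is large. We take $y$ large enough for this to hold for $\ell>y$, and write $i_p$ for the index of $\langle P\rangle$ in $E(\mathbf F_p)$.

For the ordinary primes we follow Gupta and Murty [1]. We include the argument because we need it for all orders $\mathcal O$.

**5.2. Lemma.** *For large $x$, the number of split primes $p\in(x,2x]$ for which $i_p$ has a prime factor $\ell>y$ is $O(x/(yL))$.*

**Proof.** Let $\pi\in\mathcal O$ be the Frobenius endomorphism at a prime $\mathfrak p\mid p$, and suppose $\ell\mid i_p$. There are two cases.

In the first, $\ell$ divides $\pi-1$, and $\mathfrak p$ splits completely in $K(E[\ell])$. In the second, $\ell=\mathfrak l\bar{\mathfrak l}$ splits, only $\mathfrak l$ divides $\pi-1$, and $P\in\ell E(\mathbf F_p)$. Then $\mathfrak p$ splits completely in the field cut out by the action of $G^+$ on $X_\ell/E[\bar{\mathfrak l}]$.

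Both fields have degree $\gg\ell^2$. By 5.1, the range $y<\ell\le x^{1/2-\varepsilon}$ contributes $O(x/(yL))$.

For larger $\ell$, the first case allows $O(x/\ell^2)$ values of $\pi$, which is negligible in total. In the second case, the Brun–Titchmarsh inequality for $K$ [13] allows $O(x/(\ell L))$ values when $\ell\le x^{1/2+\varepsilon}$. These add up to $O(\varepsilon x/L)$.

For $\ell>x^{1/2+\varepsilon}$, the group $\mathcal OP\subset\ell E(\mathbf F_p)$ has order $O(x^{1/2-\varepsilon})$. So some non-zero $\beta\in\mathcal O$ of norm $O(x^{1/2-\varepsilon})$ kills $P$ modulo $\mathfrak p$. The point $\beta P$ has height $O(N\beta)$, so it vanishes modulo $O(N\beta)$ primes. This leaves $O(x^{1-2\varepsilon})$ primes. Take $\varepsilon=1/y$. ∎

**5.3. Lemma.** *Fix a small $\varepsilon>0$. For large $x$, the number of inert primes $p\in(x,2x]$ for which $i_p$ has a prime factor in $(y,x^{1/4-\varepsilon}]$ or above $x^{2/3+\varepsilon}$ is $O(x/(yL))$.*

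**Proof.** Suppose that $\ell>y$ divides $i_p$. Then $p\equiv-1\bmod\ell$, so the $\ell$-part of $E(\mathbf F_p)$ is cyclic, and $\ell Q=P$ has exactly $\ell$ solutions in $E(\mathbf F_p)$. Thus $k=\mathbf Q(Q_\ell)$ has $\ell$ primes of norm $p$, each with Frobenius $-1$ in $k(\zeta_\ell)/k$.

Here $[k:\mathbf Q]=\ell^2$ and $[k(\zeta_\ell):k]=\ell-1$. By 5.1, the number of such $p$ is
$$\ll\frac{x}{\ell^2L}+\ell x^{1/2}L.$$
This can be summed over $y<\ell\le x^{1/4-\varepsilon}$.

If $\ell>x^{2/3+\varepsilon}$, then $P$ has order $m\ll x^{1/3-\varepsilon}$ modulo $p$. As $mP$ vanishes modulo $O(m^2)$ primes, this happens for $O(x^{1-3\varepsilon})$ primes. ∎

**5.4. Theorem.** *If alternative (i) of Theorem 2.4 holds, then the supersingular primes at which $P$ is primitive have positive lower density.*

**Proof.** Fix a large $y$, take $\Omega$ as in 2.4, and put $C=\Omega\cap S(y)$. Consider the primes $p\in(x,2x]$ with Frobenius in $C$. We measure sets of primes in units of $x/L$, and remove the following four sets.

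1. The primes in Lemma 5.3. These have size $O(1/y)$.
2. The primes for which $p+1$ has a prime factor $\ell\in(x^{1/4-\varepsilon},x^{1/2-\varepsilon}]$. For such $\ell$, the field $\mathbf Q(\zeta_\ell)$ is linearly disjoint from the fixed finite extension defining $C$. By 5.1 and Mertens' theorem, their size is at most $\nu(C)\log2+O(\varepsilon)$.
3. The primes for which $p+1$ has a prime factor in $(x^{1/2-\varepsilon},x^{1/2+\varepsilon})$. By the Brun–Titchmarsh inequality, these have size $O(\varepsilon)$.
4. The primes in Corollary 4.3. Since $C$ lies in the congruence set $\Omega$, their size is at most $\kappa\nu(\Omega)+O(\varepsilon)$.

Suppose that $p$ remains and that a prime $\ell$ divides $i_p$. Then $\ell>y$ and $\ell\mid p+1$, so $\ell\in[x^{1/2+\varepsilon},x^{2/3+\varepsilon}]$. The cofactor $(p+1)/\ell$ is less than $x^{1/2}$, so it is $x^{1/4}$-smooth by 2 and 3. This is excluded by 4. Hence $P$ is primitive at all remaining primes.

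Now let $\varepsilon\to0$. Since $\nu(C)\ge\nu(\Omega)/2$ and $(1-\log2)/2>0.153$, the bound 4.2 shows that the lower density is at least
$$(1-\log2)\nu(C)-\kappa\nu(\Omega)-O(1/y)\ \ge\ \frac{\nu(\Omega)}{100}-O(1/y).$$
As $\nu(\Omega)\gg1/\log y$, this is positive for large $y$. ∎

**Proof of Theorem 1.2.** Statement (d) implies (a) and (c), and (c) implies (b). If (a) holds, then every $S(y)$ contains a Frobenius element, and (b) follows by compactness.

Assume (b). If $S$ meets $G^+$, then Lemmas 2.2 and 5.2 show that the lower density is at least $c(\log y)^{-2}-O(1/y)$ for some $c>0$. This is positive for large $y$. If $S$ does not meet $G^+$, then it meets $G^-$ and alternative (i) of Theorem 2.4 holds. In that case Theorem 5.4 gives (d). ∎

## 6. Criteria at supersingular primes

Theorem 2.4 uses only the conditions at $2$ and $3$. Together with Theorem 5.4, it gives a finite test.

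**6.1. Theorem.** *Suppose that $K\ne\mathbf Q(\sqrt{-3})$, or that $E(\mathbf Q)$ has a point of order $2$. If $S_2\cap S_3\cap G^-$ is non-empty, then $P$ is primitive at a set of supersingular primes of positive lower density. Otherwise it is primitive at only finitely many supersingular primes.* ∎

We apply this to two families in which the ordinary primes contribute nothing.

**6.2. Corollary.** *Let $d$ be a non-zero integer, and let $P$ be a rational point of infinite order on one of the curves*
$$y^2=x^3+21dx^2+112d^2x,\qquad y^2=x^3+d^2x.$$
*If $x(P)$ is not a square, then $P$ is primitive at a set of primes of positive lower density. If $x(P)$ is a square, then $P$ is primitive at only finitely many primes.*

**Proof.** The curves have complex multiplication by $K=\mathbf Q(\sqrt D)$, with $D=-7$ and $D=-1$ respectively, and $\mathbf Q(E[2])=K$. So $S_2\subset G^-$. The homomorphism $\sigma\mapsto\sigma Q_2-Q_2\bmod\langle(0,0)\rangle$ is the quadratic character of $\sqrt{x(P)}$. Hence $S_2$ consists of the elements that change the signs of both $\sqrt D$ and $\sqrt{x(P)}$. It is empty if $x(P)$ is a square.

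Otherwise, as $x(P)$ is positive, the only possible relation between $D$, $x(P)$ and $-3$ modulo squares is that their product is a square. So some element of $S_2$ fixes $\sqrt{-3}$. This element lies in $S_3$, and Theorem 6.1 applies. ∎

For example, the point $(2,20)$ on $y^2=x^3+196x$ is primitive at a positive proportion of the primes, and all of these primes are supersingular.

The exact density remains open. To obtain it, one would have to show that the prime factors of $p+1$ between $p^{1/4}$ and $p^{2/3}$ rarely divide $i_p$, whereas our argument avoids them. For curves without complex multiplication the group order is no longer a shifted prime, and the method does not apply.
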